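\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage{enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
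\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}

\begin{document}

\title[Sharp dimension bounds under nonnegative Ricci curvature]{Sharp dimension bounds on polarized affine varieties and K\"ahler manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete K\"ahler manifold of dimension $n$ with nonnegative Ricci curvature. We show that for every integer $d\ge1$ the holomorphic functions of growth at most $d$ form a space of dimension at most $\binom{n+d}{n}$, with equality only for flat $\CC^n$. The same bound holds for the Hilbert function of a polarized affine variety, with possibly irrational Reeb field, that has a smooth link and a K\"ahler cone metric of nonnegative Ricci curvature. On cones, the proof goes through a sharp Gagliardo--Nirenberg inequality. We pass from $M$ to its tangent cones, which need not be unique, by bounding the volume of a growth filtration.
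\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, varieties and manifolds are complex and connected. Let $(X=\Spec R,\xi)$ be a polarized affine variety of dimension $n$, with weight decomposition $R=\bigoplus_\alpha R_\alpha$. Put
\[R_m=\bigoplus_{\la\alpha,\xi\ra\le m}R_\alpha,\qquad N_m=\dim R_m,\qquad \vol(\xi)=\lim_{m\to\infty}\frac{N_m}{m^n/n!}.\]
Wu \cite{Wu} defined the volume of a filtration of $R$ by averaging its jumping numbers on $R_m$ and letting $m\to\infty$, and related it to the non-Archimedean Monge--Amp\`ere energy that appears in the K-stability of cones. If $X$ carries a K\"ahler cone metric with $\Ric\ge0$, then Bishop's inequality reads $\vol(\xi)\le1$, see \cite{GMSY}. In this paper we show that the comparison with $\CC^n$ already holds for each integer $m$, before the limit is taken.

This is the conical case of a question in function theory. For a complete K\"ahler manifold $(M,p)$ of dimension $n$, let
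\[\cO_d(M)=\{f\in\cO(M): |f|\le C_f(1+\mathrm{dist}(p,\cdot))^d\}.\]
Yau asked for sharp Euclidean bounds on the dimensions of spaces of harmonic and of holomorphic functions of polynomial growth under nonnegative curvature. The inequality $\dim\cO_d(M)\le\dim\cO_d(\CC^n)$ was proved for nonnegative bisectional curvature by Ni \cite{Ni} and Chen--Fu--Yin--Zhu \cite{CFYZ}, and for nonnegative holomorphic sectional curvature by Liu \cite{Liu16}. Those proofs bound the vanishing order of a function by its degree, which is false if only $\Ric\ge0$.

Under $\Ric\ge0$, the sharp bound for $d=1$ follows from \cite{LT}, and finite dimensionality from \cite{CM}. Liu \cite{Liu21} obtained a bound $Cd^n$ with $C$ depending on the volume growth, and Wang \cite{Wang} recently obtained $C(n)d^n$. For harmonic functions, a counterexample to the sharp bound in integer degree is given in \cite{OAI}. Our main result is that for holomorphic functions the sharp bound is true.

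\begin{thm}\label{main}
Let $M$ be a complete K\"ahler manifold of dimension $n$ with $\Ric\ge0$, and let $d\ge1$ be an integer. Then
\[\dim\cO_d(M)\le\binom{n+d}{n}.\]
Equality holds if and only if $M$ is holomorphically isometric to $\CC^n$.
\end{thm}

No assumption is made on the volume growth or on the tangent cones at infinity. The latter can be non-unique even for Euclidean volume growth \cite{DZ}. The heart of the proof is the following statement about cones.

\begin{thm}\label{cone}
Let $(X,\xi)$ be either
\begin{enumerate}[(a)]
\item a polarized affine variety of dimension $n\ge2$, smooth away from the vertex, with a K\"ahler cone metric of Reeb field $\xi$ and $\Ric\ge0$; or
\item a tangent cone at infinity of a complete K\"ahler $n$-manifold with $\Ric\ge0$ and Euclidean volume growth.
\end{enumerate}
Let $d\ge1$ be an integer. Let $(e_j)$ be a homogeneous basis of $R_d$, of degrees $a_j$, orthonormal for the probability measure proportional to $e^{-r^2}d\vol$. Then
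\begin{equation}\label{pointwise}
\sum_j\frac{d!}{\Gamma(d-a_j+1)}\,|e_j|^2\le(1+r^2)^d\quad\text{on }X.
\end{equation}
Moreover $N_d\le\binom{n+d}{n}$, with equality only if $X$ is flat $\CC^n$.
\end{thm}

In case (b), $\xi$ and $R$ are defined in Section \ref{reeb}. By \cite{CS}, case (a) includes the K-polystable Fano cones with an isolated singularity and normalized Reeb field. The integrality of $d$ is needed: the Ricci-flat cone $\{z_1^2+\dots+z_4^2=0\}$ has $N_{3/2}=5$, while $\CC^3$ has $N_{3/2}=4$.

The closest earlier result is due to Lyu--Zhang \cite{LZ}, who compared $h^0(-mK)$ of a K-semistable Fano manifold with that of projective space, using jets and slope semistability. On a cone this concerns one weight at a time, whereas $R_d$ may involve many more than $d+1$ weights. We instead homogenize $f\in R_d$ to a multivalued function on $X\times\CC$ and compare its $L^p$ norms by a sharp Gagliardo--Nirenberg inequality. Such comparisons were derived from Sobolev-type inequalities on model spaces by Carlen \cite{Car} and Bodmann \cite{Bod}, and the two K\"ahler Bochner identities were used for Sobolev inequalities in \cite{BM}. Here the Bochner formula fails along $X\times\{0\}$ because the weights are not integers. Our induction on the exponent avoids this by differentiating the extremal function only along $X$.

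To reach Theorem \ref{main}, we need a single tangent cone on which all of $\cO_d(M)$ has degree at most $d$. We obtain it from a three circle inequality (Proposition \ref{three}). Decay on a fixed ball of $M$ filters the functions on a tangent cone. We bound the volume of this filtration from above by Berndtsson's convexity \cite{Bern}, in the spirit of Berman's proof that K\"ahler--Einstein varieties are K-semistable \cite{Berman}, and from below by counting functions. This step, and no other, uses the recent preprint of Dai--Liu \cite{DL}. When the volume growth is not Euclidean, a Wronskian argument gives a stronger bound.

\subsection*{Organization} Section 2 collects the results that we use. In Section 3 we construct the Reeb field and the Bochner inequalities on a tangent cone. Section 4 proves Theorem \ref{cone}. Section 5 proves Theorem \ref{main} for Euclidean volume growth, and Section 6 treats the remaining case.

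\section{Background}

\subsection{Bochner identities}
On a K\"ahler manifold, $\Delta$ is one quarter of the Laplace--Beltrami operator. We normalize so that on $\CC^n$ the K\"ahler form is $dd^c|z|^2$ and $|\partial z_j|=1$. Define complex bilinear pairings
\[\Gamma(a,b)=\tfrac14g(\nabla a,\nabla b),\qquad\{a,b\}=\tfrac14g(J\nabla a,\nabla b).\]
Then
\begin{equation}\label{pairings}
\la\partial a,\partial b\ra=\Gamma(a,\bar b)+\ii\{a,\bar b\},\qquad\la\db a,\db b\ra=\Gamma(a,\bar b)-\ii\{a,\bar b\}.
\end{equation}
Given a smooth real function $\rho$, put $\Box a=-\Delta a+\la\partial a,\partial\rho\ra$ and $\overline\Box a=-\Delta a+\la\db a,\db\rho\ra$. If $\Ric\ge0$ and $a$ has compact support, integration by parts in $L^2(e^{-\rho})$ gives
\begin{equation}\label{bochner}
\|\nabla^{1,0}\partial a\|^2\le\|\Box a\|^2-\|\partial a\|^2+\epsilon,\qquad
\|\nabla^{0,1}\partial a\|^2\le\Re\la\Box a,\overline\Box a\ra+\epsilon,
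\end{equation}
where $\epsilon=C(n)\int|\Hess\rho-2g|\,|\nabla a|^2e^{-\rho}$. Indeed, the curvature term in the first identity is $\Ric+\partial\db\rho$, and in the second it is the $(2,0)$ part of $\Hess\rho$.

For gradient estimates, mean value inequalities and Green's function bounds under $\Ric\ge0$ we refer to \cite{Li}.

\subsection{Tangent cones at infinity}\label{tangent}
From now on $(M,g,p)$ is a complete noncompact K\"ahler $n$-manifold with $\Ric\ge0$; Theorem \ref{main} is trivial for compact $M$. Let
\[\theta=\lim_{r\to\infty}\frac{\vol B(p,r)}{\pi^nr^{2n}/n!}\in[0,1].\]
Assume $\theta>0$, and let $M_i=(M,r_i^{-2}g,p)$ with $r_i\to\infty$. We use the following standard facts \cite{CC96, CC97, Ding, AH17, AH18}.

\begin{enumerate}[(1)]
\item A subsequence of $M_i$ converges, with its volume measure, to a metric cone $(X,o)$, which is an $\mathrm{RCD}(0,2n)$ space. Its ball $B_r$ about $o$ has volume $\theta\pi^nr^{2n}/n!$. Almost every point of $X$ is regular, that is, has Euclidean tangent cone. Along convergent sequences of such spaces the heat kernels converge, with uniform Gaussian bounds.
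\item Sequences bounded in $H^1_{\mathrm{loc}}(M_i)$ subconverge in $L^2_{\mathrm{loc}}$, and energy is lower semicontinuous. Every element of $H^1_{\mathrm{loc}}(X)$ is a strong limit. Locally bounded harmonic functions subconverge locally uniformly and strongly in $H^1_{\mathrm{loc}}$. Every harmonic function on $X$ is such a limit, on exhausting balls. Likewise $\rho:=r^2$ is a limit of functions $\rho_i$ with $\Delta\rho_i=n$.
\item Let $H_\lambda$ be the finite dimensional space of harmonic functions on $X$ that are homogeneous of degree $\lambda$. A harmonic function on $B_r$ is the sum of its components in the $H_\lambda$, locally uniformly and in $H^1_{\mathrm{loc}}$.
\end{enumerate}

Let $\gamma$ be the probability measure proportional to $e^{-\rho}d\vol$. The form $\int\Gamma(a,\bar a)\,d\gamma$ has generator $L=-\Delta+\frac12r\partial_r$. Its spectrum is discrete. A complete system of eigenfunctions is given by elements of $H_\lambda$ times Laguerre polynomials of degree $j$ in $\rho$, with eigenvalues $j+\lambda/2$. We write $\cP$ for their linear span, which is dense in $H^1(\gamma)$. The same notation applies to the cones in Theorem \ref{cone}(a).

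\subsection{Holomorphic functions near a cone}
We state the next two results only in the cases that we need.

\begin{thm}[{\cite[Theorem 1.4, Proposition 2.4]{LS}}]\label{charts}
For every small $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose a ball $B(x,1/\delta)$ in a complete K\"ahler $n$-manifold with $\Ric\ge0$ is $\delta$-close to a Euclidean ball. Then on $B(x,1)$ there are a holomorphic chart, which is an $\varepsilon$-Gromov--Hausdorff approximation onto its image, and a function $\phi$ with $dd^c\phi=\omega$ and $|\phi-\mathrm{dist}(x,\cdot)^2|<\varepsilon$. Limits of such charts are homeomorphisms onto their images.
\end{thm}

These limits make the open set of almost regular points of $X$ into a complex manifold. Let $\cO_X$ be the sheaf of continuous functions that are holomorphic on this set.

\begin{thm}[{\cite[Theorems 1.1 and 1.6]{DL}}]\label{dailiu}
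Assume $\theta>0$.
\begin{enumerate}[(1)]
\item For $0<\eta<1/2$ there are $c>0$ and $N$ such that, for all large $r$, there is a holomorphic map $H\colon B(p,2r)\to\CC^N$ with $H(p)=0$, $|H|\le1$, and $|H(x)-H(y)|\ge c$ whenever $x,y\in\overline B(p,r)$ and $\mathrm{dist}(x,y)\ge\eta r$.
\item For every tangent cone at infinity, $(X,\cO_X)$ is a normal complex space.
\end{enumerate}
\end{thm}

\subsection{Convexity of Bergman kernels}
We recall the proof of the following form of Berndtsson's theorem \cite{Bern}.

\begin{lem}\label{convex}
Let $\Omega\Subset M$ be an open set containing $p$ with a smooth psh exhaustion. Let $\varphi_\tau(x)$ be smooth near $\overline\Omega\times\RR$, and assume $\varphi_{\Re\zeta}(x)$ is psh in $(x,\zeta)$. Put
\[\cK_\tau=\sup\Big\{|f(p)|^2: f\in\cO(\Omega),\ \int_\Omega|f|^2e^{-\varphi_\tau}d\vol\le1\Big\}.\]
Then $\log\cK_\tau$ is convex in $\tau$.
\end{lem}

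\begin{proof}
Let $k$ be the reproducing kernel at $p$ and $P$ the Bergman projection. Differentiating the reproducing property gives $\dot k=P(\dot\varphi k)$. Hence $\dot\cK=\la P(\dot\varphi k),k\ra$ and
\[\ddot\cK=\la\ddot\varphi k,k\ra-\|(1-P)(\dot\varphi k)\|^2+\|P(\dot\varphi k)\|^2.\]
Regard functions as $n$-forms with values in the semipositive bundle $K_M^{-1}$. The $L^2$ estimate \cite[VIII.6.1]{Dem} and plurisubharmonicity in $(x,\zeta)$ give $\|(1-P)(\dot\varphi k)\|^2\le\la\ddot\varphi k,k\ra$. So $\cK\ddot\cK\ge\dot\cK^2$.
\end{proof}

\section{The Reeb field of a tangent cone}\label{reeb}

The Reeb action on tangent cones was found by Liu \cite{Liu18}. We need its generator together with a Bochner inequality, and we construct both directly.

\begin{prop}\label{calculus}
Let $X$ be as in Theorem \ref{cone}. In case (b), after passing to a subsequence, the brackets $\{a_i,b_i\}$ converge in $L^1_{\mathrm{loc}}$ whenever $a_i\to a$ and $b_i\to b$ strongly in $H^1_{\mathrm{loc}}$. The limit $\{a,b\}$ depends only on $a,b$ and obeys the chain rule. Define $\la\partial a,\partial b\ra$ and $\la\db a,\db b\ra$ by \eqref{pairings}, and put $\xi=2\{\rho,\cdot\}$ and $Q=-\ii\,\xi$. In both cases the following hold.
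\begin{enumerate}[(1)]
\item $\xi$ is divergence free, and $\xi\Gamma(a,b)=\Gamma(\xi a,b)+\Gamma(a,\xi b)$ for $a,b\in\cP$. The operator $Q$ preserves each $H_\lambda$, is symmetric, and commutes with $L$.
\item In $L^2(\gamma)$ we have $\|\partial a\|^2=\la(L+\frac Q2)a,a\ra$ and $\|\db a\|^2=\la(L-\frac Q2)a,a\ra$. The nonzero eigenvalues of $L\pm\frac Q2$ are at least $1$.
\item For real $a\in\cP$ and $0<\sigma<1$,
\[4\big\|\partial|\partial a|\big\|^2\le\frac{\la(L^2+\frac14Q^2-L)a,a\ra}{\sigma}+\frac{\la(L^2-\frac14Q^2)a,a\ra}{1-\sigma}.\]
\end{enumerate}
\end{prop}

\begin{proof}
Consider case (b). Approximating $\rho$ and a real basis of each $H_\lambda$ as in Section \ref{tangent}, we get approximations $a_i$ of every $a\in\cP$. They are locally uniformly Lipschitz. Bochner's formula, integrated against the cutoff functions of \cite{CC96}, bounds their Hessians in $L^2_{\mathrm{loc}}$. It also gives $2\Delta(|\nabla\rho_i|^2-4\rho_i)\ge|\Hess\rho_i-2g|^2$. Since $|\nabla\rho_i|^2-4\rho_i\to0$ in $L^1_{\mathrm{loc}}$, we obtain
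\begin{equation}\label{hess}
\Hess\rho_i-2g\to0\quad\text{in }L^2_{\mathrm{loc}}.
\end{equation}

For $a,b\in\cP$, the functions $\Gamma(a_i,b_i)$ and $\{a_i,b_i\}$ are bounded in $L^\infty_{\mathrm{loc}}\cap H^1_{\mathrm{loc}}$. By a diagonal argument they converge in $L^2_{\mathrm{loc}}$. The bound $\{a,b\}^2\le\Gamma(a,a)\Gamma(b,b)$ for real functions and the density of $\cP$ extend the convergence to all strongly convergent sequences. The chain rule passes to the limit. So does the identity $\int\{a,b\}\,d\vol=0$ for compactly supported $b$, which holds because $\omega$ is closed. In particular $\xi$ is divergence free, and $\xi\rho=0$.

On $M_i$ the Killing identity in (1) holds with an error $O(|\Hess\rho_i-2g|)$, so it holds on $X$ by \eqref{hess}. The same is true with $b$ replaced by $\psi=\chi(\rho)b$, where $\chi$ is a cutoff. For $h\in H_\lambda$ we get
\[\int\Gamma(\xi h,\psi)\,d\vol=-\int\Gamma(h,\xi\psi)\,d\vol=0,\qquad\Gamma(\rho,\xi h)=\xi\Gamma(\rho,h)=\tfrac\lambda2\xi h.\]
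Thus $\xi h\in H_\lambda$, and (1) follows. The identity $\int\{a,be^{-\rho}\}\,d\vol=0$ gives $\int\{a,b\}\,d\gamma=-\frac12\int(\xi a)b\,d\gamma$, which proves the formulas in (2).

Now apply \eqref{bochner} to $\chi(\rho_i/S)a_i$ with weight $\rho_i$. Let $i\to\infty$ and then $S\to\infty$. The errors vanish by \eqref{hess}. The Laplacians of these functions are expressed through first derivatives of $\rho_i$ and of harmonic functions, so they converge strongly. Hence $\Box$ and $\overline\Box$ become $L+\frac Q2$ and $L-\frac Q2$ in the limit. The first inequality gives $(L+\frac Q2)^2\ge L+\frac Q2$, which together with its conjugate completes (2). Part (3) follows from both inequalities, the Kato inequality
\[2\big|\partial|\partial a|\big|\le|\nabla^{1,0}\partial a|+|\nabla^{0,1}\partial a|,\]
the bound $(x+y)^2\le x^2/\sigma+y^2/(1-\sigma)$, and lower semicontinuity of energy.

In case (a) we compute directly on $X\setminus\{o\}$, where $\Hess\rho=2g$. Nonconstant homogeneous harmonic functions have degree at least $1$ by Lichnerowicz's theorem. The boundary terms at the vertex are therefore $O(r^{2n-2})$ and vanish.
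\end{proof}

We call a function $f$ on an open subset of $X$ \emph{holomorphic} if it is harmonic and $|\db f|=0$. Limits of holomorphic functions on $M_i$ are holomorphic. If $f,f'$ are holomorphic, then $\Gamma(f,f')=0$ by \eqref{pairings}. So $ff'$ is holomorphic, and $\log(\varepsilon+|f|^2)$ is subharmonic for $\varepsilon>0$. Put
\[R^a=\{f\in H_a:Qf=af\},\qquad R=\bigoplus_aR^a,\qquad R_m=\bigoplus_{a\le m}R^a.\]
By Proposition \ref{calculus}(2), $R^a$ consists of the holomorphic elements of $H_a$, and $R$ spans the kernel of $L-\frac Q2$. In case (a) this is the coordinate ring.

A holomorphic function $f$ on $B_r$ satisfies $(r\partial_r-Q)f=2\la\db f,\db\rho\ra=0$, so its homogeneous components lie in $R$. The lowest nonzero one is its \emph{initial form}, and $\ord f$ is the degree of that form.

Finally, $R\subset\cO_X(X)$ in case (b). Indeed, the approximations of $f\in R$ have $\db f_i\to0$ in $L^2_{\mathrm{loc}}$. The charts of Theorem \ref{charts} are uniformly Lipschitz, so $\db f_i\to0$ as currents in these charts.

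\section{The Hilbert function of a K\"ahler cone}

In this section $X$ is as in Theorem \ref{cone}. Note that $X=\CC$ is allowed in case (b).

\subsection{Homogenization}
We work on $X\times(0,\infty)$ with the probability measure $\fm=\gamma\otimes e^{-\mu}d\mu$. One may think of $\mu$ as $|t|^2$ on $X\times\CC$, and of functions of $(x,\mu)$ as multivalued functions invariant under the diagonal Reeb flow. The symbol $\partial$ always refers to $X$ alone. Put
\[D^\pm=\sqrt\mu\,\partial_\mu\pm\frac{Q}{2\sqrt\mu},\]
and for real $g$ define
\[\cE(g)=\int\big(|\partial g|^2+|D^-g|^2\big)\,d\fm=\int\Big(|\partial g|^2+\mu(\partial_\mu g)^2+\frac{(\xi g)^2}{4\mu}\Big)d\fm.\]
Let $\cH$ be the space of $g\in L^2(\fm)$ that are locally of class $H^1$ in each variable and have $\cE(g)<\infty$. It is stable under composition with Lipschitz functions.

Expanding in joint eigenfunctions of $L$ and $Q$, we see that $\cE$ is the closed form of
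\[\cL=L+T,\qquad T=-\mu\partial_\mu^2-(1-\mu)\partial_\mu+\frac{Q^2}{4\mu}.\]
Where $Q=q$, the operator $T$ has the complete system of Laguerre eigenfunctions $\mu^{|q|/2}L_j^{(|q|)}(\mu)$, with eigenvalues $j+|q|/2$. In particular $\cH\subset L^2(\fm)$ is compact.

\begin{lem}\label{kato}
If $G$ is real and in the domain of $\cL$, then $|\partial G|\in\cH$, and for $0<\sigma<1$,
\[4\cE(|\partial G|)\le\frac{\la(\cL-1)G,LG\ra}{\sigma}+\frac{\la\cL G,LG\ra}{1-\sigma}.\]
\end{lem}

\begin{proof}
The right side is continuous in the graph norm and the left side is lower semicontinuous. So we may assume that $G$ is a finite sum of eigenfunctions. By Proposition \ref{calculus}(1),
\[D^-|\partial G|^2=\la\partial D^-G,\partial G\ra+\la\partial G,\partial D^+G\ra,\]
and hence $2\big|D^-|\partial G|\big|\le|\partial D^-G|+|\partial D^+G|$. The Laguerre eigenfunctions with $q\ne0$ vanish at $\mu=0$. Integration by parts therefore gives $(D^\pm)^*D^\pm=T\pm\frac Q2$ as forms, and
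\[\|\partial D^\pm G\|^2=\la(L+\tfrac Q2)(T\pm\tfrac Q2)G,G\ra=\la(LT\pm\tfrac14Q^2)G,G\ra.\]
The terms odd in $Q$ drop out because $G$ is real. Thus
\[4\big\|D^-|\partial G|\big\|^2\le\frac{\la(LT-\frac14Q^2)G,G\ra}{\sigma}+\frac{\la(LT+\frac14Q^2)G,G\ra}{1-\sigma}.\]
Add Proposition \ref{calculus}(3), integrated in $\mu$. The terms in $Q^2$ cancel.
\end{proof}

\subsection{A sharp Gagliardo--Nirenberg inequality}

\begin{thm}\label{GN}
Let $K\ge2$ be an integer and $s=K/2$. For real $g\in\cH$,
\[s\|g\|_2^2-\cE(g)\le\frac{s^2}{((K-1)!)^{1/(K-1)}}\,\|g\|_{2-2/K}^2.\]
\end{thm}

Equality holds for $g=\mu^s$.

\begin{proof}
For $K=2$ it is enough to show that $\cL\ge1$ on the orthogonal complement of the constants. On joint eigenfunctions with $L>0$, this follows by letting $\sigma\to0$ in Lemma \ref{kato}. Those with $L=0$ depend only on $\mu$, and their eigenvalues are $0,1,2,\dots$.

Let $K\ge3$, and assume the theorem for $K-1$ on all cones. Let $\kappa\ge s$ be the supremum of $(s\|g\|_2^2-\cE(g))/\|g\|^2_{2-2/K}$. Compactness of $\cH\subset L^2$ gives $s\|g\|_2^2\le\frac12\cE(g)+C\|g\|^2_{2-2/K}$. So $\kappa$ is finite and is attained by some $G\ge0$. Write $G=W^s$ and $Z_j=\int W^jd\fm$. After scaling $G$, the Euler--Lagrange equation is
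\begin{equation}\label{EL}
\cL G=sG-s^2G^{1-1/s},
\end{equation}
and $\kappa=s^2Z_{K-1}^{-1/(K-1)}$. In particular $G$ lies in the domain of $\cL$. Set
\[s'=\frac{K-1}2,\qquad\Lambda=\Big(\frac{Z_{K-2}}{(K-2)!}\Big)^{1/(K-2)},\qquad y=\frac{Z_{K-1}}{(K-1)Z_{K-2}}.\]
We must prove $Z_{K-1}\ge(K-1)!$, that is,
\begin{equation}\label{goal}
y\Lambda^{K-2}\ge1.
\end{equation}
The induction hypothesis and H\"older's inequality give
\begin{equation}\label{ind}
s'\|g\|_2^2-\cE(g)\le s'^2\Lambda\int_{\{W>0\}}\frac{g^2}{W}\,d\fm
\end{equation}
for every $g\in\cH$ that vanishes almost everywhere on $\{W=0\}$. We use two different test functions. Below, powers $G^\beta$ with $0<\beta<1$ are handled by using $(G+\varepsilon)^\beta$ and monotone convergence.

\smallskip
\emph{Case 1: $y\le1$.} Pairing \eqref{EL} with $G^{1-1/s}$ shows that $W^{s'}=G^{1-1/K}$ belongs to $\cH$, and that
\[\cE(W^{s'})=\frac{s'^2}{s-1}\,(Z_{K-1}-sZ_{K-2}).\]
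This is nonnegative, so $y\ge s/(K-1)>1/2$. Inserting $g=W^{s'}$ in \eqref{ind} gives $\Lambda\ge1+\frac{2(1-y)}{K-2}$. By Bernoulli's inequality,
\[y\Lambda^{K-2}\ge y(3-2y)=1+(2y-1)(1-y)\ge1.\]

\emph{Case 2: $y>1$ and $\partial G\not\equiv0$.} Take $g=|\partial G|$, which vanishes almost everywhere on $\{W=0\}$, and put $I=\int_{\{W>0\}}g^2W^{-1}d\fm$. By \eqref{EL},
\[\la G,LG\ra=\|g\|_2^2,\qquad\la\cL G,LG\ra=s\|g\|_2^2-s(s-1)I.\]
In particular $0<I<\infty$. Lemma \ref{kato} with $\sigma=(s-1)/(K-1)$ yields
\[\cE(g)\le s'\|g\|_2^2-s'^2I.\]
Comparing with \eqref{ind}, we get $\Lambda\ge1$, and \eqref{goal} follows.

\smallskip
\emph{Case 3: $y>1$ and $G=G(\mu)$.} A constant solution of \eqref{EL} has $y=s/(K-1)<1$, so $G$ is not constant. If $X=\CC$, then $G(\rho)$ has the same distribution and energy as $G(\mu)$. It is thus another maximizer, and Case 2 applies to it. So the theorem holds at level $K$ on $\CC$. For functions of $\mu$ alone, neither side of the inequality depends on $X$. This settles Case 3 for every $X$.
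\end{proof}

\subsection{Proof of Theorem \ref{cone}}
Let $f=\sum_af_a\in R_d$ with $f_a\in R^a$. Put
\[F=\sum_af_a\,\mu^{(d-a)/2},\qquad E=(d-Q)F=2\mu\,\partial_\mu F.\]
Let $K>d$ be an integer, $\beta=K/d$, and $g=|F|^\beta$. The chain rule gives
\[|\partial g|^2=\tfrac{\beta^2}4|F|^{2\beta-2}|\partial F|^2,\qquad|D^-g|^2=\tfrac{\beta^2}4|F|^{2\beta-2}|E|^2/\mu.\]
Only positive powers of $\mu$ occur in $E$, so $g\in\cH$.

Pairing $(L+\frac Q2)F=QF$ with $|F|^{2\beta-2}F$ gives
\[\beta\int|F|^{2\beta-2}|\partial F|^2\,d\fm=\int|F|^{2\beta-2}\bar F\,QF\,d\fm.\]
The derivation $\delta=\partial_\mu+Q/(2\mu)$ satisfies
\[\delta F=\frac{d}{2\mu}F,\qquad\delta E=\frac{d}{2\mu}E,\qquad\delta\bar F=-\frac{d}{2\mu}\bar F+\frac{\bar E}{\mu}.\]
Apply it to $\Phi=|F|^{2\beta-2}\bar FE$. Since $\Phi\to0$ as $\mu\to0$, we have $\int\delta\Phi\,d\fm=\int\Phi\,d\fm$, that is,
\[\beta\int|F|^{2\beta-2}|E|^2\mu^{-1}\,d\fm=\int|F|^{2\beta-2}\bar FE\,d\fm.\]
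Adding the two identities and using $QF+E=dF$, we find $\cE(g)=\frac K4\|g\|_2^2$.

With $Y_K=\int|F|^{2K/d}d\fm$, Theorem \ref{GN} now reads
\[\Big(\frac{Y_K}{K!}\Big)^{1/K}\le\Big(\frac{Y_{K-1}}{(K-1)!}\Big)^{1/(K-1)}\qquad(K>d).\]
The function $w=|F|^{2/d}/(\rho+\mu)$ is bounded and continuous, and it is invariant under simultaneous scaling of $\rho$ and $\mu$. Hence $Y_K/K!=\binom{n+K}n\int w^Kd\fm$, and the left side above tends to $\sup w$. We conclude that
\[|F|^2\le\frac{(\rho+\mu)^d}{d!}\int|F|^2d\fm=\frac{(\rho+\mu)^d}{d!}\sum_a\Gamma(d-a+1)\|f_a\|^2_{L^2(\gamma)}.\]
Taking the supremum over $f$ gives
\begin{equation}\label{kernel}
\sum_j\frac{d!}{\Gamma(d-a_j+1)}\,|e_j|^2\mu^{d-a_j}\le(\rho+\mu)^d.
\end{equation}
At $\mu=1$ this is \eqref{pointwise}. Integrating against $\fm$ gives $d!\,N_d\le(n+d)!/n!$.

If equality holds, then \eqref{kernel} is an identity. The coefficient of $\mu^{d-1}$ gives $\sum_{a_j=1}|e_j|^2=\rho$, so $\dim R^1=\int\rho\,d\gamma=n$. Thus the link has $2n$ independent real eigenfunctions with eigenvalue $2n-1$. By Obata's theorem, in the form \cite{Ket}, it is the round sphere. \qed

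\section{Volume and growth filtrations}

In this section $\theta>0$, and $M_i\to X$ is a tangent cone at infinity as in Proposition \ref{calculus}. Balls $B(p,r)$ are taken in the original metric of $M$.

\subsection{The volume of a tangent cone}
For $k>0$, let $(e_j)$ be an orthonormal basis of $R$ in $L^2(e^{-k\rho}d\vol)$, and put
\[b_k=(\pi/k)^n\sum_j|e_j|^2e^{-k\rho}.\]

\begin{prop}\label{weyl}
We have $b_k\le C(n,\theta)$, and $b_k\to1$ at every regular point as $k\to\infty$. Moreover $N_m=(\theta+o(1))m^n/n!$. The upper bound $N_m\le(\theta+o(1))m^n/n!$ is uniform over all tangent cones at infinity of $M$.
\end{prop}

\begin{proof}
Rescale the metric so that $k=1$, and let $h_x$ be the heat kernel of $\Delta$ at time $1$ with pole $x$. For $f\in R$ put $u=|f|^2e^{-\rho}$. Since $\log|f|$ is subharmonic and $\Delta\rho=n$, Jensen's inequality gives
\[\log u(x)\le n+\int h_x\log u\le n+\int h_x\log h_x+\log\int u.\]
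This proves $b_k\le C$. On $\CC^n$ we have $n+\int h_x\log h_x=-n\log\pi$.

Let $X_l\to X'$ be tangent cones, $k_l\to\infty$, and $x_l\to x$ with $x$ regular. By volume convergence and Bishop--Gromov, the rescalings of $(X_l,x_l)$ converge to $\CC^n$. Hence $\limsup b_{k_l}(x_l)\le1$. For $f\in R^a$, the function $k\rho$ has the Gamma law of parameter $n+a$ under the normalized measure $|f|^2e^{-k\rho}d\vol$. So for $\varepsilon>0$,
\[N_{k_l}(X_l)\le(1+o(1))(k_l/\pi)^n\int_{\{\rho<1+\varepsilon\}}b_{k_l}\le\big((1+\varepsilon)^n\theta+o(1)\big)\frac{k_l^n}{n!}.\]
Since the set of tangent cones is compact, the uniform upper bound follows.

For the lower bound, fix a regular point $x$, a large $S$ and a small $\varepsilon$. For large $k$, Theorem \ref{charts} gives charts $z_i$ and potentials $\phi_i$ on balls of radius $4S/\sqrt k$ in $M_i$. They subconverge to $z$ and $\phi$, with $k|\phi-\mathrm{dist}(x,\cdot)^2|\le\varepsilon$. By \eqref{hess}, $dd^c(\rho_i-\phi_i)\to0$ as currents in the charts. Thus $\rho-\phi=2\Re\ell(z)$ on $B(x,2S/\sqrt k)$ for a holomorphic function $\ell$. The function $e=\exp(k\ell(z))$ is holomorphic, and $|e|^2e^{-k\rho}=e^{-k\phi}$.

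Let $\chi$ be a Lipschitz cutoff between the radii $S/\sqrt k$ and $2S/\sqrt k$. Let $f$ be the projection of $\chi e$ to the closure of $R$ in $L^2(e^{-k\rho}d\vol)$. For this weight, the form $\|\db a\|^2$ has eigenvalues $k(j+\frac{\lambda-q}2)$, where $q$ runs over the eigenvalues of $Q$ on $H_\lambda$. The nonzero ones are at least $k$ by Proposition \ref{calculus}(2). Hence
\[\|f-\chi e\|^2\le k^{-1}\|\db(\chi e)\|^2\le CS^{2n}e^{-S^2}k^{-n},\qquad\|\chi e\|^2\le(e^\varepsilon+o(1))(\pi/k)^n.\]
The mean value inequality on $B(x,1/\sqrt k)$ bounds $|f-e|^2e^{-k\rho}$ at $x$ by $CS^{2n}e^{-S^2}$. Letting $S\to\infty$ and $\varepsilon\to0$ gives $\liminf b_k(x)\ge1$.

Finally, by dominated convergence,
\[\sum_a(1+1/k)^{-n-a}\dim R^a=(k/\pi)^n\int b_ke^{-\rho}d\vol\sim\theta k^n,\]
and Karamata's Tauberian theorem gives the asymptotics of $N_m$.
\end{proof}

Let $\|f\|_r^2$ be the average of $|f|^2$ over $B(p,r)$, or over $B_r$ on a cone. For a finite dimensional space $U$ of holomorphic functions put
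\[\delta_U(r,r')=\tfrac12\log\det\big(\|\cdot\|_r^2/\|\cdot\|_{r'}^2\big).\]
Let $a_1\le a_2\le\cdots$ be the degrees of a homogeneous basis of $R$.

\begin{lem}\label{det}
There are constants $C_N$ and $\sigma_N$, with $\sigma_N\ge(1-o(1))(a_1+\dots+a_N)$ as $N\to\infty$, such that
\[\delta_U(r,1)\ge\sigma_N\log r-C_N\]
for every $r\ge1$ and every $N$-dimensional space $U$ of $L^2$ holomorphic functions on $B(p,r)$.
\end{lem}

\begin{proof}
Let $\sigma_N+1$ be the infimum, over all tangent cones, of the sum of the lowest $N$ degrees. Proposition \ref{weyl} gives the stated lower bound for $\sigma_N$. It suffices to prove $\delta_U(r,r/2)\ge\sigma_N\log2$ for large $r$, uniformly in $U$.

Suppose this fails along a sequence $r\to\infty$, and take bases orthonormal for $\|\cdot\|_r$. They subconverge to holomorphic functions on the unit ball of a tangent cone. The limits have Gram matrix at most the identity on $B_1$, and Gram determinant at least $4^{-\sigma_N}$ on $B_{1/2}$. But on the cone $\|f\|_{1/2}^2=\sum_a4^{-a}\|f_a\|_1^2$, so this determinant is at most $4^{-\sigma_N-1}$.
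\end{proof}

\subsection{Lifting functions}
We say that $f\in R$ \emph{lifts} if it is a locally uniform limit of holomorphic functions on exhausting balls of $M_i$.

\begin{lem}\label{lift}
After passing to a subsequence, there is a nonzero homogeneous $h\in R$ with the following property. If $\varepsilon_i\to0$ slowly enough and $r_i$ is replaced by $\varepsilon_ir_i$, then the limit is still $X$, and every element of $hR$ lifts.
\end{lem}

\begin{proof}
Apply Theorem \ref{dailiu}(1) with $r=r_i$ and a sequence of values $\eta\to0$. After taking a diagonal subsequence, limits of holomorphic functions separate the points of $B_1\subset X$. They are sections of $\cO_X$. An intersection of analytic subsets of $B_1\times B_1$ is locally a finite intersection. So finitely many of these functions form a map $H=\lim H_i$ that is injective near $o$.

The germ of $H$ is then finite and bimeromorphic onto its image. So there is a nonzero germ $v\in\cO_{X,o}$ such that each element of $v\,\cO_{X,o}$ equals $\Psi\circ H$ for a convergent power series $\Psi$. For $f\in R$, the function $vf$ is therefore the limit of holomorphic functions $\Psi\circ H_i$ near $o$. This applies to $v$ itself. Let $h$ be the initial form of $v$. For homogeneous $f$, we have $\varepsilon^{-\deg(hf)}(vf)(\varepsilon x)\to(hf)(x)$ locally uniformly as $\varepsilon\to0$. A diagonal argument over a countable basis of $R$ finishes the proof.
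\end{proof}

\subsection{A three circle inequality}

\begin{prop}\label{three}
Let $u_i$ be holomorphic on $B(p,r_i)$ and converge locally uniformly to $u\not\equiv0$ on $B_1\subset X$. Then
\[\sup_{B(p,1)}|u_i|\ge r_i^{-\ord u-o(1)}.\]
\end{prop}

\begin{proof}
Let $a=\ord u$. Suppose that along a subsequence
\begin{equation}\label{decay}
\sup_{B(p,1)}|u_i|\le r_i^{-a-\eta}
\end{equation}
for some $\eta>0$. Apply Lemma \ref{lift} with $\log\varepsilon_i=o(\log r_i)$, replace $u_i$ by $\varepsilon_i^{-a}u_i$, and decrease $\eta$. We may then assume that $u\in R^a$, that $u_i\to u$ on exhausting balls, and that all of $hR$ lifts. Note that $R$ is a domain by Theorem \ref{dailiu}(2).

Put $\kappa=1+3a/\eta$ and $c=e^{-\kappa-1}/n!$. Choose $A>\kappa+3$ so large that
\[\int_A^\infty\frac{n\,t^{n+1}}{(n+1)!}e^{-t}dt<\frac c2.\]
Let $S$ be large, $\Lambda>\max(A,S^2)$, and $k$ large. We will let $i\to\infty$, then $k\to\infty$, then $S\to\infty$.

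\smallskip
\emph{Step 1: the filtration.} Write $U_t=hR\cap R_t$, and give $U=U_{\Lambda k}$ the inner product of $L^2(e^{-k\rho}d\vol)$. Let $P_t$ be the orthogonal projection of $U$ onto $U\cap R_t$. Put
\[j=\lceil3k/\eta\rceil,\qquad t_0=ja+k=\kappa k+O(1),\qquad E=u^jU_k\subset U_{t_0}.\]
Choose linear lifts $\iota_i$ of $U$. On $E$ we take them to be $u_i^j$ times lifts of $U_k$, so that \eqref{decay} gives
\begin{equation}\label{Edecay}
\|\iota_if\|_1\le Cr_i^{-t_0-2k}\|f\|\qquad(f\in E).
\end{equation}
Write $\|\iota_if\|_1^2=\la r_i^{-2\nu_i}f,f\ra$, with $\nu_i$ a Hermitian operator on $U$. Its eigenvalues play the role of jumping numbers. Let $\hat\nu_i$ be obtained by truncating them to the interval $[0,Ak]$, and pass to a subsequence with $\hat\nu_i\to\nu$.

\smallskip
\emph{Step 2: a lower bound for the volume.} Apply Lemma \ref{det} to the span of the lowest eigenvectors of $\nu_i$, for each possible dimension. It shows that the sum of the lowest $N$ eigenvalues of $\nu$ is at least
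\[\min_{0\le N'\le N}\big(\sigma_{N'}+(N-N')Ak\big)\ge\sum_{l\le N}\min(a_l,Ak)-o(k^{n+1}),\]
uniformly in $N\le\dim U$, where $\sigma_0=0$. The eigenvalues of $Q$ on $U$ are the numbers $a_l+\deg h$. By Ky Fan's principle, uniformly for $t\le Ak$,
\[\tr(\nu P_t)\ge\tr(QP_t)-o(k^{n+1}).\]
By \eqref{Edecay}, $\la\nu f,f\ra\ge(t_0+2k)\|f\|^2$ on $E$. For $t_0\le t\le t_0+k$, split $U_t$ into $E$ and its orthogonal complement, and use Ky Fan's principle on the latter. This improves the estimate to
\[\tr(\nu P_t)\ge\tr(QP_t)+k\dim E-o(k^{n+1}).\]
By Proposition \ref{weyl}, $\dim E\sim\theta k^n/n!$ and $\tr(QP_{kt})\sim\theta n(kt)^{n+1}/(n+1)!$ for $0<t\le A$. Since $e^{-Q/k}=\int_0^\infty P_{kt}e^{-t}dt$ and $\nu\ge0$, the choice of $A$ gives
\begin{equation}\label{lower}
\liminf_{k\to\infty}\frac{\tr(\nu e^{-Q/k})}{\theta k^{n+1}}\ge n+\frac c2.
\end{equation}

\emph{Step 3: convexity.} Apply Theorem \ref{dailiu}(1) with $\eta=1/4$ and $r=4Sr_i$, and call the resulting map and constant $H_i$ and $c_1$. The set
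\[\Omega_i=\{x\in B(p,2Sr_i):|H_i(x)|<c_1\}\]
lies in $B(p,Sr_i)$ and has the psh exhaustion $-\log(c_1^2-|H_i|^2)$. By the gradient estimate it contains $B(p,c_0Sr_i)$, with $c_0>0$ independent of $S$ and $i$.

Let $(e_l)$ be an orthonormal eigenbasis of $\hat\nu_i$, with eigenvalues $\lambda_l$. Consider the Fubini--Study weights
\[\varphi^i_\tau=\frac1k\log\Big(1+\sum_le^{\tau\lambda_l}|\iota_ie_l|^2\Big).\]
Let $\cK_\tau$ be as in Lemma \ref{convex}, for $\Omega_i$ and the volume form of $M_i$. Testing with constants shows that $\cK_0$ is bounded below. For $\tau_i=2\log r_i$, the weights $\varphi^i_{\tau_i}$ are bounded above on $B(p,1/2)$, independently of $i$. This ball has volume comparable to $r_i^{-2n}$ in $M_i$, so the mean value inequality gives $\log\cK_{\tau_i}\le n\tau_i+C$. By convexity, for each fixed $\tau>0$,
\begin{equation}\label{slope}
\cK_0^{-1}\le e^{n\tau+o(1)}\cK_\tau^{-1}\le e^{n\tau+o(1)}\int_{\Omega_i}e^{-\varphi^i_\tau}d\vol.
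\end{equation}

As $i\to\infty$, $\varphi^i_\tau$ converges to the function $\varphi_\tau$ on $X$ defined in the same way from $\nu$. Since $U$ is graded, $\xi\varphi_0=0$. So elements of $R$ of positive degree integrate to zero against $e^{-\varphi_0}$ on each ball $B_r$. Every holomorphic $f$ on $B_{c_0S}$ thus satisfies
\[\int_{B_{c_0S}}|f|^2e^{-\varphi_0}\ge|f(o)|^2\int_{B_{c_0S}}e^{-\varphi_0}.\]
Apply this to a limit of the extremal functions for $\cK_0$. We also have $\varphi_\tau\ge\varphi_0+\tau\dot\varphi_0$ and $0\le\dot\varphi_0\le A$. Hence \eqref{slope} gives
\begin{equation}\label{upper}
e^{-n\tau}\int_{B_{c_0S}}e^{-\varphi_0}\le\int_{B_S}(1-\tau\dot\varphi_0+\tau^2A^2)\,e^{-\varphi_0}.
\end{equation}

\emph{Step 4: conclusion.} Define $b_k^U$ like $b_k$, using a basis of $U$. The space $U$ has codimension $o(k^n)$ in $R_{\Lambda k}$. Homogeneous functions of degree greater than $\Lambda k$ have exponentially small mass on $B_S$, because $\Lambda>S^2$. So Proposition \ref{weyl} gives $b_k^U\to1$ in $L^1(B_S)$, and $b_k^U\le C$ everywhere. It follows that $e^{-\varphi_0}\to e^{-\rho}$ in $L^1(B_S)$. Directly from the definitions,
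\[\int_X\dot\varphi_0\,b_k^Ue^{-\rho}d\vol=\frac{\pi^n}{k^{n+1}}\tr\big(\nu(1+1/k)^{-n-Q}\big)+o(1).\]
By \eqref{lower}, this is at least $\theta\pi^n(n+c/2)-o(1)$. The part of the integral outside $B_S$ tends to zero as $S\to\infty$, uniformly in $k$. Let $k\to\infty$ and then $S\to\infty$ in \eqref{upper}, and divide by $\int_Xe^{-\rho}=\theta\pi^n$. We obtain
\[e^{-n\tau}\le1-\tau(n+c/2)+\tau^2A^2\]
for every $\tau>0$. This is false for small $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{main} for Euclidean volume growth}
Let $V\subset\cO_d(M)$ have finite dimension $N$. As in \cite{CM}, we select scales using the growth of a Gram determinant. Put
\[\ell=\liminf_{m\to\infty}\frac{\delta_V(2^{m+1},2^m)}{\log2}.\]
This is finite, since $\delta_V(r,1)\le Nd\log r+C$ and $\|\cdot\|_r\le C\|\cdot\|_{2r}$. Choose $r_i=2^{m_i}$ realizing the lower limit, with $M_i\to X$. On $V$, the norms $\|\cdot\|_{r_i}$ and $\|\cdot\|_{2r_i}$ are uniformly equivalent.

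Choose bases $f_{i,1},\dots,f_{i,N}$ of $V$ that are orthonormal for $\|\cdot\|_{r_i}$ and orthogonal for $\|\cdot\|_1$. Passing to a subsequence, we may assume that
\[\|f_{i,j}\|_1=r_i^{-\nu_j+o(1)},\qquad\nu_1\le\dots\le\nu_N\le d,\]
and that $f_{i,j}\to f_j$ locally uniformly on $B_2\subset X$. The $f_j$ span a space $V_\infty$ of dimension $N$. Let $a'_1\le\dots\le a'_N$ be the jumping numbers of the filtration of $V_\infty$ by $\ord$.

By Proposition \ref{three}, every nonzero combination of $f_j,\dots,f_N$ has order at least $\nu_j$. So $a'_j\ge\nu_j$ for all $j$. By the Cauchy--Binet formula, the Gram determinant of $V_\infty$ for $\|\cdot\|_r$ is a sum of powers of $r$ with nonnegative coefficients and exponents at least $2\sum a'_j$. Together with Fatou's lemma this gives
\[\sum_ja'_j\le\frac{\delta_{V_\infty}(2,1)}{\log2}\le\ell\le\lim_{i\to\infty}\frac{\delta_V(r_i,1)}{\log r_i}=\sum_j\nu_j.\]
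Hence $a'_j=\nu_j\le d$ for every $j$. The initial forms of $V_\infty$ therefore span an $N$-dimensional subspace of $R_d$, and Theorem \ref{cone} gives $N\le\binom{n+d}n$.

If equality holds, then $X$ is Euclidean. So $\theta=1$, and $M$ is flat $\CC^n$ by the rigidity in the Bishop--Gromov theorem. \qed

\section{The collapsed case}

It remains to treat $\theta=0$. We first show that functions of polynomial growth then depend on fewer than $n$ variables. In this section $r=\mathrm{dist}(p,\cdot)$.

\begin{lem}\label{collapse}
If $\theta=0$, then $\dim\cO_k(M)=o(k^n)$. In particular, $df_1\wedge\dots\wedge df_n=0$ for all holomorphic $f_1,\dots,f_n$ of polynomial growth.
\end{lem}

\begin{proof}
Let $U\subset\cO_k(M)$ have dimension $N$. For $\beta>0$, let $G(\beta)$ be its Gram determinant in $L^2(e^{-\beta r^2})$. Let $B_\beta=\sum|e_j|^2e^{-\beta r^2}$ for an orthonormal basis. Laplacian comparison gives $\Delta u\ge-n\beta u$ for $u=|f|^2e^{-\beta r^2}$. By the mean value inequality,
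\[B_\beta(x)\le C(n)/\vol B(x,\beta^{-1/2}).\]
We have $-\beta\frac{d}{d\beta}\log G=\int\beta r^2B_\beta$, and $G(\beta)\le C\beta^{-N(k+n)}$ for $\beta\le1$. So $\int\beta r^2B_\beta\le N(k+n+1)$ along a sequence $\beta\to0$. At least half of the mass of $B_\beta$ then lies in $\{r\le m\beta^{-1/2}\}$, where $m^2=2(k+n+1)$. Therefore
\[N\le C(n)\,m^{2n}\sup_ZI_m(Z),\qquad I_m(Z)=\int_{B_1}\frac{d\upsilon(x)}{m^{2n}\upsilon(B(x,1/m))}.\]
Here $(Z,\upsilon)$ runs over the compact set of blow-down limits of $M$ with their renormalized limit measures.

Each $I_m$ is continuous on this set, and $I_m$ decreases in $m$ by Bishop--Gromov. Since $\theta=0$, every $Z$ has Hausdorff dimension at most $2n-1$ \cite[Theorem 3.1]{CC97}. So $m^{2n}\upsilon(B(x,1/m))\to\infty$ for $\upsilon$-almost every $x$, and $I_m(Z)\to0$. By Dini's theorem the convergence is uniform, which proves the first claim. For the second, $n$ algebraically independent functions would give $\dim\cO_k(M)\ge ck^n$.
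\end{proof}

Let $V\subset\cO_d(M)$ be a subspace of dimension $N$ containing the constants. For $j\ge1$ put
\[V_j(x)=\{f\in V/\CC:f-f(x)\text{ vanishes to order at least }j\text{ at }x\}.\]
On the complement $M^\circ$ of a proper analytic subset, these form holomorphic subbundles of the trivial bundle $V_1=V/\CC$. Let $n_j$ be the rank of $V_j/V_{j+1}$, and put $n_0=1$. The next lemma is a noncompact counterpart of the jet inequality of \cite{LZ}. The proof follows the Ahlfors--Weyl treatment of associated curves \cite{Weyl}.

\begin{lem}\label{wronskian}
We have $\sum_jjn_j\le d(N-1)$.
\end{lem}

\begin{proof}
We may assume $N>1$ and $p\in M^\circ$. Fix a Hermitian metric on $V/\CC$. Put $m_j=\sum_{l=1}^jn_l$ and $w_j=\sum_{l=1}^jln_l$. On $M^\circ$, taking the leading Taylor term gives injections $\tau_j\colon V_j/V_{j+1}\to\Sym^jT^*M$. Consider the nonzero section
\[\cW_j=\det\tau_1\otimes\dots\otimes\det\tau_j\quad\text{of}\quad{\textstyle\bigwedge^{m_j}}(V/\CC)^*\otimes(T^*M)^{\otimes w_j}.\]
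It extends holomorphically to $M$. Indeed, the wedge product of the $j$-jets of $m_j$ elements of $V/\CC$ has total order at least $w_j$ on $M^\circ$, hence everywhere, and $\cW_j$ is its part of order $w_j$.

For $j\ge2$, let $\beta_j$ be the second fundamental form of $V_j\subset V_1$. Differentiating a local section $f$ of $V_j$ in a direction $v$ gives a section of $V_{j-1}$ with leading term $-\partial_v\tau_j(f)$. Thus $|\tau_j|\le C|\tau_{j-1}||\beta_j|$. The gradient estimate gives $|\tau_1|\le C(1+r)^{d-1}$, and so
\begin{equation}\label{Wbound}
|\cW_j|\le C(1+r)^{(d-1)m_j}\Big(\sum_{2\le l\le j}|\beta_l|^2\Big)^{(w_j-m_j)/2}.
\end{equation}
For $j=1$ the last factor is absent.

Since $\Ric\ge0$, the logarithm of the norm of a holomorphic covariant tensor is subharmonic. Locally on $M^\circ$, $\cW_j$ is the product of such a tensor and a Pl\"ucker vector of $V_1/V_{j+1}$. Hence $\Delta\log|\cW_j|^2\ge|\beta_{j+1}|^2$ as measures on $M$. The lower bound for the Dirichlet Green's function gives
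\begin{equation}\label{mass}
\frac{S^2}{\vol B(p,S)}\int_{B(p,S)}|\beta_{j+1}|^2\le C\log\frac{\sup_{B(p,2S)}|\cW_j|}{|\cW_j(p)|}.
\end{equation}

We claim that for $S\ge2$,
\[\sup_{B(p,S)}|\cW_j|\le CS^{dm_j-w_j}(\log S)^C.\]
Assume this for all smaller indices. By \eqref{mass}, the average of $|\beta_l|^2$ over $B(p,S)$ is $O(S^{-2}\log S)$ for $2\le l\le j$. Apply the mean value inequality to the subharmonic function $|\cW_j|^\varepsilon$, with $\varepsilon>0$ small. Then \eqref{Wbound} and Jensen's inequality give the claim for $j$.

The maximum principle now forces $w_j\le dm_j$. For large $j$ we have $m_j=N-1$, and this is the lemma.
\end{proof}

The following result completes the proof of Theorem \ref{main}.

\begin{thm}
If $\theta=0$ and $d\ge1$ is an integer, then $\dim\cO_d(M)\le\binom{n+d}n-d$.
\end{thm}

\begin{proof}
Let $V$ be as above. By Lemma \ref{collapse} and the constant rank theorem, near a general point all elements of $V$ are functions of $n-1$ of the coordinates in some chart. So $n_j$ is at most the coefficient of $t^j$ in $(1-t)^{-(n-1)}$. By Lemma \ref{wronskian},
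\[N+d\le\sum_{j\ge0}(d+1-j)n_j\le\sum_{j=0}^d(d+1-j)n_j.\]
The last sum is at most the coefficient of $t^d$ in $(1-t)^{-2}(1-t)^{-(n-1)}$, which is $\binom{n+d}n$.
\end{proof}

\end{document}
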